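# Property (τ) for log-concave measures, up to logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an even probability $e^{-V}dx$ on $\mathbb R^n$ with $I\le\nabla^2V\le\kappa I$ satisfies Maurey's property (τ) with the best possible cost function, dilated by a factor $C\log^{14}(2\kappa)$ independent of $n$ (Corollary 1). We then show that for every log-concave vector and every norm, the $p$-th central moment of a Lipschitz function is controlled by the moments of linear functions, up to a power of $\log p+\log\log n$ (Theorem 2). The main step is an exchange of two independent copies of the vector, keeping their sum fixed (Lemma 2).

**Introduction.** A concentration inequality says by how much a set of measure $1/2$ must be enlarged in order to contain all the mass except $e^{-p}$. Half-spaces show that for a symmetric log-concave vector $X$ with law $\mu$ one must add, up to a constant factor, at least the body $Z_p(\mu)$ whose support function is $\theta\mapsto\|\theta\cdot X\|_p$. This is also sufficient for the Gaussian measure and, by Talagrand's inequality, for the exponential measure. Maurey [12] derived both facts from his property (τ) for a couple $(\mu,w)$:
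$$\int e^{\varphi\square w}d\mu\int e^{-\varphi}d\mu\le1,\qquad(\varphi\square w)(x)=\inf_y\{\varphi(y)+w(x-y)\},$$
for all bounded measurable $\varphi$.

Latała and Wojtaszczyk [11] observed that for even $\mu$ a convex cost $w$ cannot exceed the Legendre transform $\Lambda^*$ of $\Lambda(\theta)=\log Ee^{\theta\cdot X}$. They conjectured that $(\mu,\Lambda^*(\cdot/C))$ satisfies (τ) for every even log-concave $\mu$, and they proved this for product measures and for $\ell_r^n$ balls. The conjecture implies that for every norm and every function $f$ which is 1-Lipschitz for it,
$$\|f(X)-Ef(X)\|_p\le C\sigma_p,\qquad\sigma_p=\sup_{\|\theta\|_*\le1}\|\theta\cdot(X-EX)\|_p.\tag{$*$}$$

Several consequences of the conjecture were obtained recently. The case $p=2$ of $(*)$ amounts to the Kannan–Lovász–Simonovits (KLS) conjecture, now a theorem ([1], [3], [19]; see also [14]): *the Poincaré constant of a log-concave probability is at most $C$ times the operator norm of its covariance.* We shall use this theorem. By itself it gives $(*)$ with $Cp$ in place of $C$. Gaussian concentration in the Euclidean norm for subgaussian log-concave measures is proved in [15]. Zhang [21] proved the one-sided inequality $(E\|X\|^p)^{1/p}\le E\|X\|+C\sigma_p$ for centered $X$.

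We obtain here $(*)$ for all log-concave vectors, all norms and all Lipschitz functions, with the constant $C\log^{14}(p\log(en))$. When $I\le\nabla^2V\le\kappa I$ we obtain the conjectured property (τ) with the constant $C\log^{14}(2\kappa)$; the uniform convexity argument of [12] gives $\sqrt{2\kappa}$. We have not removed these logarithms, so the conjecture itself remains open.

Section I contains the exchange argument. It reduces concentration to an estimate in which the gradient of $f$ is replaced by a fixed vector. In section II we state this estimate and deduce property (τ). The estimate is proved in section III. In section IV we pass to arbitrary log-concave measures.

The letters $c,C$ denote positive universal constants, and $G,\Gamma$, with or without indices, denote standard Gaussian vectors. Relative entropy is written $H(\cdot|\cdot)$.

## I. Exchanging two copies

For a convex function $U$ set
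$$B_U(y|x)=U(y)-U(x)-\nabla U(x)\cdot(y-x).$$
A random vector $W$ with density $e^{-U}$ is called *regular* if $U$ is smooth and $\nabla^2U$ lies between two positive multiples of the identity. We then put
$$D_W(\theta)=E\sup_w\{\theta\cdot w-B_U(W+w|W)\}=E\big[U^*(\nabla U(W)+\theta)-U^*(\nabla U(W))-\theta\cdot W\big].$$
This function is convex and nonnegative, and it vanishes at $0$. It is additive over independent components, and $D_G(\theta)=|\theta|^2/2$.

Let $T$ be the Brenier map from a regular density $e^{-U}$ to another one $e^{-U'}$. By Caffarelli's theorem [5], $T$ is $\sqrt{b/a}$-Lipschitz if $\nabla^2U\le bI$ and $\nabla^2U'\ge aI$. A change of variables and an integration by parts give
$$\log\det\nabla T=U'(T)-U,\qquad E\,\nabla U(W)\cdot(TW-W)=E\operatorname{tr}(\nabla T-I).\tag1$$
Hence, with $F(s)=s-\log(1+s)\ge0$, we have the known identity (see [6])
$$H(e^{-U'}|e^{-U})=E\big[B_U(TW|W)+\operatorname{tr}F(\nabla T-I)\big].\tag2$$
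The same computation applies to a block triangular map made of Brenier maps between successive conditional laws. Only the diagonal blocks of $\nabla T$ then appear.

For $0<s<1$ put
$$J_s(z,d)=(1-s)U(z-sd)+sU(z+(1-s)d)-U(z).$$

**Lemma 1.** *Let $W$ be regular and $M_s(\theta,z)=\sup_d\{s(1-s)\,\theta\cdot d-J_s(z,d)\}$. Then*
$$\log Ee^{M_s(\theta,W)}\le s(1-s)\big(D_W(\theta)+D_W(-\theta)\big).$$

Proof: The function $\tilde U=U-M_s(\theta,\cdot)$ is an inf-convolution, and
$$\tilde U^*(\xi)=(1-s)U^*(\xi-s\theta)+sU^*(\xi+(1-s)\theta).$$
So $e^{-\tilde U}$ is proportional to a regular density. Let $T$ be the Brenier map onto it. By (1) and $F\ge0$,
$$\log\int e^{-\tilde U}\le E\big[U(W)-\tilde U(TW)+\nabla U(W)\cdot(TW-W)\big]\le E(\tilde U^*-U^*)(\nabla U(W)).$$
(This form of Prékopa's inequality is in [7].) The last expression equals $(1-s)D_W(-s\theta)+sD_W((1-s)\theta)$, and we conclude by convexity. ∎

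In the next Lemma the convexity of the potentials enters only through averages, taken for a fixed $\theta$.

**Lemma 2.** *Let $X$ have a strongly log-concave density, and let $Z$ be regular and independent of $X$. Let $N$ be a regular vector which is a linear function of $(X,Z)$, and assume that $X=L_1N+L_2Z$ for some linear maps $L_1,L_2$. Put*
$$D(\theta)=\sum_\pm\big(D_N(\pm L_1^T\theta)+D_Z(\pm L_2^T\theta)\big).$$
*If $f$ is $C^1$ and Lipschitz, with $Ee^{f(X)}=1$, then*
$$Ef(X)e^{f(X)}\le\tfrac12\sup_xD(4\nabla f(x)).$$

Proof: Let $\mu$ be the law of $X$. Put $\nu=e^f\mu$ and $h=H(\nu|\mu)=\int f\,d\nu$, and call $\bar D$ the supremum in the statement. Complete $N$ to linear coordinates $(N,N^c)$ for $(X,Z)$.

Take an independent copy of everything, marked with a tilde. Let $\pi$ be the joint law of the two copies, and put $\pi_0=e^{f(x)}\pi$ and $\pi_1=e^{f(\tilde x)}\pi$. The sum $Y=N+\tilde N$ has the same law under $\pi_0$ and $\pi_1$. Under both measures, $N^c$ and $\tilde N^c$ are independent given $(N,\tilde N)$.

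We couple $\pi_0$ and $\pi_1$ as follows. The value of $Y$ is common. Given $Y$, we couple the two conditional laws of $N$ optimally for the quadratic cost. Given the outcome, we couple optimally the conditional laws of $N^c$ and, independently, those of $\tilde N^c$. We interpolate all variables linearly and mark them with an index $s\in[0,1]$.

The differential entropies of $(Y,N_s,N_s^c)$ and of $(Y,N_s,N^c_s,\tilde N^c_s)$ are concave in $s$. This follows from the chain rule and from McCann's theorem [13] on the concavity of entropy along optimal interpolations, because $N_s$ determines $N_0$ and $N_1$ when $Y$ is given.

Optimal couplings are unique, so exchanging the two copies and changing $s$ to $1-s$ preserves the law of the whole construction. Therefore $X_{1/2}$ and $\tilde X_{1/2}$ have the same law $\nu'$. The law of all the variables at time $1/2$ has entropy at most $h$ relative to the log-concave product measure $\pi$. Hence
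$$Ef(X_{1/2})\le H(\nu'|\mu)\le h/2.$$
Setting $\Delta(s)=h-Ef(X_s)$, we have $\Delta(1/2)\ge h/2$.

Let $\rho=e^{-U}$ be the law of $W=(Z,\tilde N)$ under $\pi$, and let $d=W_1-W_0$. The couple $(X_s,W_s)$ is an invertible linear image of $(Y,N_s,N^c_s)$. Its law $Q_s$ has entropy at most $h$ relative to $\mu\otimes\rho$ at $s=0$ and $s=1$. Keeping the convexity gain from $U$, we get $H(Q_s|\mu\otimes\rho)+EJ_s(W_s,d)\le h$, that is
$$H(Q_s|\nu\otimes\rho)+EJ_s(W_s,d)\le\Delta(s).\tag3$$

We have $X_s=L_1Y-LW_s$, where $L(z,\tilde n)=L_1\tilde n-L_2z$. Thus $4\Delta'(s)=E\,\theta(X_s)\cdot d$ with $\theta=4L^T\nabla f$. The definition of $M_s$, the variational formula for entropy, Lemma 1 and (3) give
$$
\begin{aligned}
4s(1-s)\Delta'(s)&\le EJ_s(W_s,d)+EM_s(\theta(X_s),W_s)\\
&\le EJ_s(W_s,d)+H(Q_s|\nu\otimes\rho)+\log\iint e^{M_s(\theta(x),z)}d\nu(x)\,d\rho(z)\\
&\le\Delta(s)+s(1-s)\bar D .
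\end{aligned}
$$
By (3) we have $\Delta\ge0$, so for $s\le1/2$ this yields $(\Delta/\sqrt s)'\le\bar D/(4\sqrt s)$. Since $\Delta(s)=O(s)$, we obtain $\Delta(1/2)\le\bar D/4$. ∎

## II. Property (τ) with the optimal cost

Let $\kappa\ge2$ and $m=\lceil\log_2\kappa\rceil$. Let $X_1,\dots,X_k$ be independent copies of an isotropic vector with smooth density $e^{-V}$, where
$$\kappa^{-1}I\le\nabla^2V\le\kappa I.\tag4$$
With independent Gaussian vectors $G_0,\dots,G_k$, define the regular vector $N^{(k)}=(N_0,\dots,N_k)$ by
$$N_0=X_1+\dots+X_k+\kappa^{-1/2}G_0,\qquad N_j=X_j+\sigma G_j\quad(1\le j\le k).$$

**Proposition.** *There are $\sigma$, $k_0$ and $1\le A\le Cm^{13}$, depending only on $m$, such that for $k\in\{k_0,k_0+1\}$ and all $\theta\in\mathbb R^n$,*
$$D_{N^{(k)}}(\theta,0,\dots,0)\le\log Ee^{A\theta\cdot X_1}.$$

We draw the consequences first.

**Theorem 1.** *Let $X$ be centered, with a density $e^{-V}$ such that $V-|x|^2/2$ is convex (possibly infinite). For $0<\varepsilon\le1$ put*
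$$\Lambda_\varepsilon(\theta)=\Lambda(\theta)+\Lambda(-\theta)+\varepsilon^2|\theta|^2,\qquad R=C\log^{14}(2/\varepsilon).$$
*Then every Lipschitz function $f$ satisfies*
$$\log Ee^{f(X)-Ef(X)}\le\operatorname*{ess\,sup}_x\Lambda_\varepsilon(R\nabla f(x)).$$

Proof: By mollification we may assume $f$ smooth. The potential of $X_1=X+\varepsilon G$ has Hessian between $I/2$ and $\varepsilon^{-2}I$. Hence (4) holds with $\kappa=2/\varepsilon^2$ in the Euclidean structure for which $X_1$ is isotropic.

In this structure build $N=N^{(k_0+1)}$. Let $N'$ be the vector of type $N^{(k_0)}$ obtained by omitting $X_1$, and put $Z=(G,G_1,N')$. Then $N$ is a linear function of $(X,Z)$, and $X=N_0-N_0'-\varepsilon G$. By the Proposition, the function $D$ of Lemma 2 satisfies $D(\theta)\le3\Lambda_\varepsilon(A\theta)$.

Since $\varepsilon^2|\theta|^2\le\Lambda_\varepsilon(\theta)\le2|\theta|^2$ and $\Lambda_\varepsilon$ is convex, we have $\Lambda_\varepsilon(\lambda\theta)\le\min(\lambda,\kappa\lambda^2)\Lambda_\varepsilon(\theta)$ for $0<\lambda\le1$. Let $\Phi(\lambda)=\log Ee^{\lambda f(X)}$. Lemma 2, applied to $\lambda f-\Phi(\lambda)$, gives
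$$\Big(\frac{\Phi(\lambda)}\lambda\Big)'\le2\min(\lambda^{-1},\kappa)\sup_x\Lambda_\varepsilon(4A\nabla f(x)).$$
Integration over $(0,1)$ produces the factor $2(1+\log\kappa)$, which we move inside $\Lambda_\varepsilon$ by convexity. ∎

**Corollary 1.** *Let $\mu=e^{-V}dx$ be even, with $\alpha I\le\nabla^2V\le\kappa\alpha I$ for some $\alpha>0$. Then the couple $\big(\mu,\Lambda^*(\cdot/\beta)\big)$ satisfies (τ), with $\beta=C\log^{14}(2\kappa)$.*

Proof: We may take $\alpha=1$. The Cramér–Rao inequality for the exponential tilts of $\mu$ gives $\Lambda(\theta)\ge|\theta|^2/(2\kappa)$. So $\Lambda_\varepsilon\le4\Lambda$ for $\varepsilon=\kappa^{-1/2}$, and Theorem 1 holds with $\Lambda$ in place of $\Lambda_\varepsilon$ once $R$ is multiplied by 4.

Let $A_0,A_1$ be sets of measure at least $e^{-p}$. Consider the norm $\|x\|=\sup\{\theta\cdot x;\ \Lambda(\theta)\le p\}$ and the function $f=\operatorname{dist}(\cdot,A_0)/R$. Then $\log Ee^{\pm(f-Ef)}\le p$. By Jensen's inequality the averages of $f$ over $A_0$ and over $A_1$ are both within $2p$ of $Ef$. Hence there are $a\in A_0$ and $b\in A_1$ with $\|b-a\|\le5Rp$. By convexity of $\Lambda$, the inequality $\|x\|\le p$ implies $\Lambda^*(x)\le p$. Thus $w(b-a)\le p$, where $w=\Lambda^*(\cdot/5R)$.

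This conclusion holds for all the powers $\mu^{\otimes j}$ with the same $R$, so we can use Gozlan's argument [9]. Let $\varphi$ be bounded and put $\chi=\varphi\square w$. Let $\nu_0$ and $\nu_1$ be the probabilities proportional to $e^{-\varphi}\mu$ and $e^\chi\mu$, and let $h_i=H(\nu_i|\mu)$. Fix $\eta>0$. By the law of large numbers under $\nu_0$ and $\nu_1$, for large $j$ the sets
$$\Big\{\frac1j\sum\varphi(x_i)\le\int\varphi\,d\nu_0+\eta\Big\},\qquad\Big\{\frac1j\sum\chi(x_i)\ge\int\chi\,d\nu_1-\eta\Big\}$$
both have $\mu^{\otimes j}$-measure at least $e^{-j(h_0+h_1+\eta)}$. Choose $a,b$ in them as above. Since $\chi(b_i)\le\varphi(a_i)+w(b_i-a_i)$, we get
$$\log\int e^\chi d\mu+\log\int e^{-\varphi}d\mu=\int\chi\,d\nu_1-\int\varphi\,d\nu_0-h_0-h_1\le3\eta.\qquad∎$$

## III. Proof of the Proposition

In this section $X$ is isotropic with density $e^{-V}$ satisfying (4), so that
$$|\theta|^2/(2\kappa)\le\Lambda(\theta)\le\kappa|\theta|^2/2.$$
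The displacement that realizes $D_{N^{(k)}}$ has a small cost in the potential, but it may be very irregular. Lemma 3 bounds the mean of a displacement whose derivative is also controlled. We shall gain this control by averaging over the noise in $m$ steps.

For a matrix $M$ with singular values $s_i$ put
$$\psi(M)=\sup_{\|\Theta\|_{op}\le1}\big\{\operatorname{tr}\Theta^TM-\tfrac12\|\Theta\|_{HS}^2\big\}=\sum_{s_i\le1}\frac{s_i^2}2+\sum_{s_i>1}\Big(s_i-\frac12\Big).$$
This function is convex. It does not increase when $M$ is multiplied by contractions, and $\psi(2M)\le4\psi(M)$. For symmetric $M>-I$ we have $\psi(M)\le4\operatorname{tr}F(M)$.

**Lemma 3.** *Let $v$ be a vector field in $W^{1,2}(e^{-V})$ with $\nabla v=M'+bM''$, where $b\ge1$. Then for every $\theta$,*
$$\theta\cdot Ev(X)\le EB_V(X+v(X)|X)+Cmb\,\big(\Lambda(\theta)+E\psi(M')+E\psi(M'')\big).$$

Proof: Put $s_i^2=2^i/\kappa$ and $t_i=s_{i+1}$. Let $\ell\le2m$ be the first index with $s_\ell^2\ge\kappa$. Consider the Markov chain $O_0=X$, $O_i=O_{i-1}+s_i\Gamma_i$ for $1\le i\le\ell$. Let $(O_i')$ be the same chain started from the tilted density $e^{\theta\cdot x-\Lambda(\theta)-V}$. The entropy of the first chain relative to the second is $\Lambda(\theta)$.

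The potentials $V_i,V_i'$ of $O_i,O_i'$ are convex, with Hessians at most $2t_i^{-2}I$. In both chains, the conditional law of the $i$-th term given the later ones has a potential with Hessian between $t_i^{-2}I/2$ and $3t_i^{-2}I$. (For $i=\ell$ there is no conditioning, and we use the lower bound in (4).)

Couple the two chains for $i=\ell,\dots,0$ by the Brenier maps between these conditional laws. These maps and their inverses are $C$-Lipschitz. The two chains then generate the same σ-fields $\mathcal G_i=\sigma(O_j;\ j\ge i)$, with $\mathcal G_{\ell+1}$ trivial. Apply (2) to the terms of index at least $i$. Their joint potential is $V_i'$ plus convex quadratic terms, so
$$EB_{V_i'}(O_i|O_i')\le\Lambda(\theta).\tag5$$

Put $\Psi_i=\nabla V_i'(O_i')-\nabla V_i(O_i)$ and $\Psi_{\ell+1}=0$. We have $\nabla V_i(O_i)=E[\nabla V(X)|O_i]$, and likewise for the tilted chain. Hence $\Psi_i=E[\Psi_0|\mathcal G_i]$. We claim that
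$$E|\Psi_i|^2\le Ct_i^{-2}\Lambda(\theta).\tag6$$

Indeed, $|\nabla V_i'(O_i')-\nabla V_i'(O_i)|^2\le4t_i^{-2}B_{V_i'}(O_i|O'_i)$, and (5) applies. It remains to estimate $(\nabla V_i-\nabla V_i')(O_i)$. For $i=0$ this is $\theta$, and $|\theta|^2\le4t_0^{-2}\Lambda(\theta)$. For $i\ge1$, the vector $s_i^2(\nabla V_i-\nabla V_i')(o)$ is the difference between the conditional means of the $(i-1)$-th terms, given that the $i$-th terms equal $o$. These conditional laws are $s_i^{-2}$-strongly log-concave, so the square of the difference is at most $2s_i^2$ times their relative entropy. The average of that entropy is at most $\Lambda(\theta)$. This proves (6).

We now use a standard covariance formula. Let $(P_t)$ be the Langevin semigroup of a probability whose potential has Hessian at least $aI$, and let $g$ be a Lipschitz map. Then $\Theta=\int_0^\infty\nabla P_tg\,dt$ satisfies
$$E(g-Eg)\cdot v=E\operatorname{tr}\Theta^T\nabla v,\qquad\|\Theta\|_{op}\le\operatorname{Lip}(g)/a,\qquad E\|\Theta\|^2_{HS}\le E|g|^2/a.$$
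Apply it to the law of $(X,O_i)$ given $\mathcal G_{i+1}$ (of $X$ alone if $i=0$). Since $\sum_{j\le i}s_j^2\le t_i^2$, we may take $a=t_i^{-2}/3$. Take $g=\Psi_i$, which is a $Ct_i^{-2}$-Lipschitz function of $O_i$ with conditional mean $\Psi_{i+1}$.

Summing over $i$, conditioning on $X$ and using (6), we obtain a matrix field $\Theta(X)$ such that
$$-E\,\Psi_0\cdot v=E\operatorname{tr}\Theta^T\nabla v,\qquad\|\Theta\|_{op}\le Cm,\qquad E\|\Theta\|_{HS}^2\le Cm^2\Lambda(\theta).$$
Finally $\theta=\nabla V(O_0')-\nabla V(X)-\Psi_0$, and the inequality $B_V(X+v|O_0')\ge0$ reads
$$v\cdot(\nabla V(O_0')-\nabla V(X))\le B_V(X+v|X)+B_V(X|O_0').$$
We conclude with (5) for $i=0$ and the definition of $\psi$. ∎

Let $\gamma$ be the Legendre transform of $\gamma^*(\eta)=\Lambda(\eta)+\Lambda(-\eta)+|\eta|^2$. The latter is the log-Laplace transform of the law $\lambda$ of $X-\tilde X+\sqrt2G$. We have
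$$|y|^2/(8\kappa)\le\gamma(y)\le|y|^2/4.\tag7$$

**Lemma 4.** *For every $n\times n$ matrix $M$ we have $\psi(M)\le Cm\,E\gamma(MG)$.*

Proof: Put $h=E\gamma(MG)$. By (7), the singular values larger than $\kappa$ contribute at most $\|M\|^2_{HS}/\kappa\le8h$.

Let $M_0$ be the part of $M$ with singular values at most $\kappa^{-1/2}$. By Jensen's inequality $E\gamma(M_0G)\le h$. Given $G$, draw $Y$ from the exponential tilt of $\lambda$ with mean $M_0G$. The law of $(G,Y)$ has entropy at most $h$ relative to the product of the Gaussian measure and $\lambda$. Hence $E|E[G|Y]|^2\le2h$.

The measure $\lambda$ has covariance $4I$ and is $(4\kappa)^{-1}$-strongly log-concave. By Talagrand's transport inequality, the law of $Y$ is within quadratic Wasserstein distance $\sqrt{8\kappa h}$ of $\lambda$. Therefore
$$\|M_0\|_{HS}^2=E\,M_0^TY\cdot E[G|Y]\le\big(2\|M_0\|_{HS}+\sqrt{8h}\big)\sqrt{2h},$$
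and $\psi(M_0)\le Ch$.

There remain $O(m)$ dyadic ranges of singular values. It is enough to show that if $d$ singular values are at least $s$, then $d\min(s^2,s)\le Ch$. Let $\mathcal E$ be the corresponding $d$-dimensional subspace of the range, and let $K_u$ be the projection of $\{\gamma\le u\}$ on $\mathcal E$. We claim that
$$\operatorname{vol}(K_u)^{1/d}\le C\big(\sqrt{u/d}+u/d\big).$$
For $u\le2$, the set $K_u$ lies in a ball of radius $C\sqrt u$, because $\gamma^*(\eta)\le C|\eta|^2$ when $|\eta|\le c$. For $2\le u\le d$ we use two known facts. First, $\{\gamma\le u\}\subset CZ_u(\lambda)$ [11]. Second, by Paouris' estimate ([16], see also [4]), $\operatorname{vol}(Z_u)^{1/d}\le C\sqrt{u/d}$ for isotropic log-concave measures in dimension $d$; we apply it to the marginal of $\lambda$ on $\mathcal E$. For larger $u$ we use $K_{tu}\subset tK_u$, $t\ge1$.

The projection of $MG$ on $\mathcal E$ has density at most $s^{-d}$. So for $u=cd\min(s^2,s)$ we have $\gamma(MG)>u$ with probability at least $1/2$. ∎

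Fix $p>0$, to be chosen later. For a random vector $y$ put
$$[y]=\inf\{t>0;\ E\gamma(y/t)\le p\}.$$
For a random matrix $M$ put $[M]=[M\Gamma]$, with $\Gamma$ independent of $M$. These norms depend only on the law, and conditional expectations decrease them. By (7),
$$\|y\|_2/\sqrt{8\kappa p}\le[y]\le\|y\|_2/(2\sqrt p).\tag8$$

We shall use the following remark twice. Let $\xi$ be a stochastic integral, or a sum of conditionally Gaussian martingale differences, whose total conditional covariance $Q$ is at most $\delta^2I$. Adding $(\delta^2I-Q)^{1/2}$ times a new Gaussian vector gives $\delta\Gamma$, where $\Gamma$ is standard Gaussian and independent of the initial σ-field. Thus $\xi$ is the conditional expectation of $\delta\Gamma$ given the original variables.

Part (i) below is Pisier's argument for the $K$-convexity constant [18]. Part (ii) is a variant of the Maurey–Pisier inequality [17].

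**Lemma 5.** *(i) If $\Gamma$ is independent of a σ-field $\mathcal F$, then $\big[E[y\otimes\Gamma|\mathcal F]\big]\le Cm\,[y]$.*

*(ii) If $y$ is a function of $X$ and of variables independent of $X$, then $[y-E_Xy]\le C\sqrt m\,[\nabla_Xy]$.*

Proof: (i) We may assume that $y$ is measurable with respect to $\mathcal F$ and $\Gamma$, and that $[y]=1$. Let $y=\sum y_j$ be its Hermite expansion in $\Gamma$. We must bound $[y_1]$.

Mehler's formula gives $[\sum t^jy_j]\le1$ for $|t|\le1$, and (8) gives $[y_j]\le\sqrt{2\kappa}$. So the polynomial $\sum_{j\le m+1}t^jy_j$ has norm at most 2 on $[-\frac12,\frac12]$. Bernstein's inequality for its derivative at 0 gives $[y_1]\le4(m+1)$.

(ii) Let $dX_t=-\nabla V(X_t)dt+\sqrt2\,dB_t$ be stationary, with semigroup $P_t$. Its Jacobian flow $\mathcal J_t$ consists of contractions. Bismut's formula reads
$$\nabla P_tg(X_0)=E[g(X_t)\xi_t|X_0],\qquad\xi_t=\frac1{\sqrt2\,t}\int_0^t\mathcal J_u^TdB_u.$$
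Testing against $g$, we see that
$$y-P_Ty=\int_0^TE[\nabla y(X_0)\xi_t\,|\,X_t=\cdot\,]\,dt.$$
By the remark above, with $\delta^2=1/(2t)$, we get $[y-P_Ty]\le\sqrt{2T}\,[\nabla y]$. By the KLS theorem and (8), we have $[P_Ty-E_Xy]\le\frac12[y-E_Xy]$ for $T=Cm$. ∎

We now choose the parameters. Let $\delta=c_0/m^3$, where $c_0$ is a small universal constant, and put
$$\sigma=\frac{2\sqrt m}\delta,\qquad h=\Big\lceil\frac{C(m+\log(1/\delta))^2}{\delta^2}\Big\rceil,\qquad\epsilon=\frac\delta{2\sqrt h},\qquad k_0=1+mh.$$
Thus $\sigma=O(m^{7/2})$ and $k_0=O(m^9)$. Write $N=N^{(k)}$ and $G_1=m^{-1/2}(g_1+\dots+g_m)$, with independent standard Gaussian vectors $g_i$. Choose $m$ disjoint groups of $h$ indices in $\{2,\dots,k\}$.

For an index $l$ in one of these groups we generate $X_l$ in two steps. Draw $\omega_l$ with the law of $X+G$. Then put $X_l=T_l(\Gamma_l)$, where $T_l$ is the Brenier map from the Gaussian measure to the law of $X$ given $X+G=\omega_l$. The matrix $M_l=\nabla T_l(\Gamma_l)$ satisfies
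$$0\le M_l\le I,\qquad EM_l\ge cI.\tag9$$
The first assertion is Caffarelli's theorem. For the second, let $S\le I$ be the conditional covariance of $X$ given $X+G$. The Gaussian Poincaré inequality gives $ES\le EM_l^2\le EM_l$. For a unit vector $e$, the function $E[e\cdot X|X+G]$ has gradient $Se$. So the KLS theorem gives
$$1\le E\,Se\cdot e+CE|Se|^2\le CE\,Se\cdot e.$$

For $0\le r\le m$, let $\mathcal A_r$ be generated by $g_1,\dots,g_r$ and by the $(\omega_l,\Gamma_l,G_l)$ of the first $r$ groups. Let $\mathcal F_r$ be generated by $\mathcal A_r$ and $X_1$.

**Lemma 6.** *Let $y(x,z)$ be $\mathbb R^n$-valued and Lipschitz in $x\in\mathbb R^{nk}$, uniformly in $z$. Assume that $y=y(X_1,\dots,X_k,N)$ is square integrable. For $r<m$, the weak derivative of $E[y|\mathcal F_r]$ with respect to $X_1$ can be written $M'+M''$, where*
$$E\psi(M')\le4E\psi(\partial_xy),\qquad[M'']\le Cm\delta\,\big[E[y|\mathcal F_{r+1}]\big]+\delta\kappa^{-1}[y].$$

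Proof: Formula (10) below contains no derivative in $z$, so by approximation we may assume $y$ smooth with bounded derivatives. Write $\partial_j$ for the derivative in the variable $N_j$. The total derivative of $y$ in $X_1$ is $\partial_{x_1}y+\partial_1y+\partial_0y$. The total derivatives in the Gaussian variables are
$$\nabla_{g_{r+1}}y=\frac\sigma{\sqrt m}\partial_1y,\qquad\nabla_{G_0}y=\frac{\partial_0y}{\sqrt\kappa},\qquad\nabla_{G_l}y=\sigma\partial_ly,\qquad\nabla_{\Gamma_l}y=(\partial_{x_l}y+\partial_ly+\partial_0y)M_l.$$

Let $l$ run through the group $r+1$ in increasing order. Let $\Pi_l$ be the product of the matrices $I-\epsilon M_i$ over the indices $i<l$ of the group, with later factors on the left. Let $\Pi$ be the full product. Then
$$I=\Pi+\epsilon\sum_lM_l\Pi_l.$$
Multiply $\partial_0y$ on the right by this identity, and integrate by parts in the Gaussian variables. We obtain
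$$\nabla_{X_1}E[y|\mathcal F_r]=E\big[\partial_xy\,K+y\otimes\xi+y\otimes\xi'\,\big|\,\mathcal F_r\big],\tag{10}$$
where
$$\xi=\frac{\sqrt m}\sigma g_{r+1}+\epsilon\sum_l\Pi_l^T(\Gamma_l-\sigma^{-1}M_lG_l),\qquad\xi'=\sqrt\kappa\,\Pi^TG_0,$$
and $K$ is the $nk\times n$ matrix whose nonzero blocks are $I$ and the $-\epsilon M_l\Pi_l$. Since $\|K\|_{op}\le2$, the first term of (10) is the required $M'$.

The vector $\xi$ is $\mathcal F_{r+1}$-measurable. It is a sum of conditionally Gaussian martingale differences, with total covariance at most $(m/\sigma^2+2\epsilon^2h)I\le\delta^2I$. So the second term equals $\delta E[\bar y\otimes\Gamma|\mathcal F_r]$ with $\bar y=E[y|\mathcal F_{r+1}]$, and Lemma 5(i) applies.

By (9) we have $E\,\Pi^T\Pi\le(1-c\epsilon)^hI$. Bessel's inequality and (8) bound the norm of the third term by $\sqrt2\,\kappa e^{-c\epsilon h/2}[y]$. This is at most $\delta\kappa^{-1}[y]$ by the choice of $h$. ∎

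We can now prove the Proposition. Fix $\theta\ne0$ and let $U$ be the potential of $N$. Let $w(z)=(w_0,\dots,w_k)$ maximize $\theta\cdot w_0-B_U(z+w|z)$; it is a bounded function of $z$. With $w=w(N)$, put
$$q=EB_U(N+w|N),\qquad p=q+\Lambda(A\theta).$$
We have to show that $\theta\cdot Ew_0\le p$.

The joint potential of $(X_1,\dots,X_k,N)$ is, up to a constant,
$$\mathcal V(x,z)=\sum_jV(x_j)+\frac1{2\sigma^2}\sum_j|z_j-x_j|^2+\frac\kappa2\Big|z_0-\sum_jx_j\Big|^2.$$
Let $x\mapsto x+v(x,z)$, with $v=(v_1,\dots,v_k)$, be the Brenier map from the conditional law given $N=z$ to the conditional law given $N=z+w(z)$. It is Lipschitz in $x$, uniformly in $z$. From (1) and $\nabla U(z)=E[\nabla_z\mathcal V|N=z]$ we get
$$q=E\Big[\sum_jB_V(X_j+v_j|X_j)+\frac1{2\sigma^2}\sum_j|w_j-v_j|^2+\frac\kappa2\Big|w_0-\sum_jv_j\Big|^2+\operatorname{tr}F(\partial_xv)\Big].\tag{11}$$
All the terms are nonnegative. With (4) and (8), this gives
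$$[v_1]\le\sqrt\kappa,\qquad[w_1-v_1]\le\sigma,\qquad E\psi(\partial_xv_1)\le4p.$$

Put $a_r=\big[E[w_1|\mathcal F_r]\big]$. In Lemma 6, for both $y=v_1$ and $y=w_1$, we have
$$[M'']\le b_r:=1+Cm\delta(a_{r+1}+\sigma).$$
For $y=w_1$ we also have $M'=0$.

Let $\eta$ be $\mathcal A_r$-measurable with $E\Lambda(\eta)\le p$. Conditionally on $\mathcal A_r$, apply Lemma 3 to $\eta$ and to the field $E[v_1|\mathcal F_r]$. Its Bregman term has mean at most $q$, by Jensen's inequality and (11). Lemma 6 gives $E\psi(M')\le16p$, and Lemma 4 gives $E\psi(M''/b_r)\le Cmp$. Hence
$$E\,\eta\cdot v_1\le Cm^2b_r\,p.\tag{12}$$
In particular (12) holds when $E\gamma^*(\eta)\le p$. By scaling, the left side is at most $Cm^2b_r\,E\gamma^*(\eta)$ for the other $\eta$. Legendre duality then gives $\big[E[v_1|\mathcal A_r]\big]\le Cm^2b_r$.

Adding Lemma 5(ii) for $E[w_1|\mathcal F_r]$, we find, for $r<m$,
$$a_r\le\sigma+Cm^2b_r\le2\sigma+\tfrac12a_{r+1},$$
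provided $c_0$ is small enough. Since $a_m\le\sqrt\kappa+\sigma$ and $2^m\ge\kappa$, it follows that $a_1\le C\sigma$ and $m^2b_0\le C\sigma$.

Now use (12) with $r=0$ and $\eta=A\theta$. It gives $A\theta\cdot Ev_1\le C\sigma p$. By symmetry the same bound holds for every $v_j$. By (11),
$$\Big|Ew_0-\sum_jEv_j\Big|^2\le2p/\kappa,\qquad\text{while}\qquad A^2|\theta|^2\le2\kappa p.$$
Altogether $\theta\cdot Ew_0\le(Ck\sigma+2)p/A$. This is at most $p$ for $A=Ck_0\sigma\le Cm^{13}$. ∎

## IV. The general log-concave case

**Theorem 2.** *Let $X$ be a log-concave vector in $\mathbb R^n$, and let $f$ be 1-Lipschitz for some norm on $\mathbb R^n$. Then for every $p\ge2$,*
$$\|f(X)-Ef(X)\|_p\le C\log^{14}\big(p\log(en)\big)\sup_{\|\theta\|_*\le1}\|\theta\cdot(X-EX)\|_p.$$

**Corollary 2.** *If $\mu$ is an even log-concave probability on $\mathbb R^n$ with a density, then for every Borel set $A$ with $\mu(A)\ge1/2$ and every $p\ge2$,*
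$$\mu\Big\{x;\ x\notin A+C\log^{14}\big(p\log(en)\big)Z_p(\mu)\Big\}\le e^{-p}.$$

Proof: Apply Theorem 2 to the distance $f$ from $A$ in the norm whose unit ball is $Z_p(\mu)$. For this norm $\sigma_p=1$. Since $f$ vanishes on $A$, we have $Ef\le2\|f-Ef\|_p$. Conclude with Markov's inequality. ∎

We turn to the proof of Theorem 2. By an affine change of variables and a truncation, we may assume that the law $\mu$ of $X$ is isotropic and compactly supported, and that $\sigma_p=1$. The dual unit ball $K$ is then contained in the Euclidean ball. Put $P=p\log(en)$ and $t=P^{-15}$.

We use Eldan's stochastic localization [8]. Let $a(s,z)$ and $A(s,z)$ be the barycenter and the covariance of the probability proportional to $e^{z\cdot x-s|x|^2/2}\mu$. Solve
$$dz_s=a(s,z_s)\,ds+dB_s,\qquad z_0=0,$$
and denote by $\mu_s,a_s,A_s$ the corresponding measure, barycenter and covariance. The following facts can be found in [10].

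- One can realize $X$ so that $\mu_s$ is its conditional law given the past $\mathcal B_s$ of $B$.
- The martingale $f_s=\int f\,d\mu_s$ satisfies $df_s=\operatorname{Cov}_{\mu_s}(f,x)\cdot dB_s$. In particular $da_s=A_sdB_s$.
- We have $A_s\le I/s$.
- If $\tau=\min(1,\inf\{s;\ \|A_s\|_{op}\ge2\})$, then $\mathbb P(\tau\le u)\le e^{-c/u}$ for $u\le c/\log^2(en)$.

So the variable $S=2/\tau$ satisfies
$$\sup_s\|A_s\|_{op}\le S,\qquad\exp\int_0^p\|A_s\|_{op}\,ds\le CpS,\qquad\|S\|_{3p}\le CP^2.\tag{13}$$
By the KLS theorem, $|\operatorname{Cov}_{\mu_s}(f,x)|\le CS$. The Burkholder–Davis–Gundy inequality gives
$$\|f_t-Ef(X)\|_p\le C\sqrt{pt}\,\|S\|_p\le C.$$

Let
$$\omega=\sup_{\theta\in K}\|\theta\cdot(x-a_t)\|_{L^p(\mu_t)}.$$
The moments of a log-concave variable grow at most linearly. So the centered log-Laplace transform of $\mu_t$ is at most $p$ on $(cp/\omega)K$.

Since $\mu_t$ is $t$-strongly log-concave, we can apply Theorem 1 to $\sqrt t\,(x-a_t)$, with $\varepsilon^2=t/p$ and $R\le C\log^{14}P$. For $\lambda=cp/(R(1+\omega))$ it gives
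$$\log\int e^{\pm\lambda(f-f_t)}d\mu_t\le3p.$$
Therefore $\|f-f_t\|_{L^p(\mu_t)}\le CR(1+\omega)$. The Theorem follows from the claim that $\|\omega\|_p\le C$.

Proof of the claim: Write $X-a_t=(X-a_p)+\int_t^pA_sdB_s$. Since $\mu_p$ is $p$-strongly log-concave, the first term contributes at most $C$ to $\omega$.

For the second term we use the rotation of Maurey and Pisier [17]. Let $\tilde B$ be an independent Brownian motion. Define $B^\alpha$ by
$$dB^\alpha=\cos\alpha\,dB+\sin\alpha\,d\tilde B\ \text{ on }[0,t],\qquad dB^\alpha=dB\ \text{ after time }t.$$
Mark with $\alpha$ the localization driven by $B^\alpha$. The vector $\int_t^pA_s^{\pi/2}dB_s$ is independent of $\mathcal B_t$ and has the law of $a_p-a_t$. So its scalar product with any $\theta\in K$ has $L^p$ norm at most 2.

Apply the Burkholder–Davis–Gundy inequality, conditionally on $\mathcal B_t$, to $\theta\cdot\int_t^p(A_s-A_s^{\pi/2})dB_s$. Bound the integrand by its operator norm, which does not depend on $\theta$. We get
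$$\|\omega\|_p\le C+Cp\sup_{t\le s\le p,\ \alpha}\big\|\,\|\partial_\alpha A_s^\alpha\|_{op}\big\|_p.\tag{14}$$

The vector $\zeta_s=\partial_\alpha z_s^\alpha$ solves $d\zeta_s=A_s^\alpha\zeta_s\,ds+1_{s\le t}\,dB_s'$, where $B'=-\sin\alpha\,B+\cos\alpha\,\tilde B$ on $[0,t]$ is independent of $B^\alpha$. Given $B^\alpha$, the vector $\zeta_s$ is therefore centered Gaussian. By (13) its covariance is at most $Ct(pS^\alpha)^2I$.

Moreover $\partial_\alpha A^\alpha_s=\sum_i\zeta_{s,i}T_i$, where
$$T_i=\int y_i\,y\otimes y\,d\mu_s^\alpha,\qquad y=x-a_s^\alpha.$$
For a unit vector $e$, put $Q=\int(y\cdot e)\,y\otimes y\,d\mu^\alpha_s$. The KLS theorem applied to the function $Qy\cdot y$ gives
$$\|Q\|_{HS}^2=\int(y\cdot e)(Qy\cdot y)\,d\mu^\alpha_s\le C(S^\alpha)^{3/2}\|Q\|_{HS}.$$
As $\|Q\|_{HS}^2=\sum_i|T_ie|^2$, this means that $\sum_iT_i^2\le C(S^\alpha)^3I$.

For symmetric $n\times n$ matrices, the operator norm of a standard Gaussian series $\sum g_iT_i$ has $L^p$ norm at most $C\sqrt{p+\log n}\,\|\sum T_i^2\|_{op}^{1/2}$ (see [20]). Applying this conditionally on $B^\alpha$, we obtain
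$$\big\|\,\|\partial_\alpha A_s^\alpha\|_{op}\big\|_p\le C\sqrt t\,p\sqrt{p+\log n}\ \|S^{5/2}\|_p\le C\sqrt t\,P^{13/2}.$$
With (14) this gives $\|\omega\|_p\le C+C\sqrt t\,P^{15/2}\le C$. ∎

**Remark.** Up to the logarithmic factor, Theorem 2 is optimal for each measure and each norm, since the elements of the dual ball are themselves 1-Lipschitz. We made no attempt to reduce the exponent 14.
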